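\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\kl}{\mathrm{kl}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\large\bf A polynomial-time approximation scheme for misspecified index
models with discrete or heavy-tailed covariates}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the computational problem of competing with the best single-index
model, with index and link both unknown, on data that need not follow the
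model. For every fixed $\gamma>0$ we construct a predictor whose risk is at
most $1+\gamma$ times the optimal risk, plus $\eps$. Its running time and
sample size are polynomial in the number of covariates and in $1/\eps$. The
covariates are independent with bounded kurtosis and unknown marginal laws,
so they may be discrete or heavy-tailed. The link may be discontinuous and
may have any fixed number of monotone pieces, and any convex Lipschitz loss
is allowed. The result extends to ReLU networks of fixed size, to Boolean
functions of a fixed number of halfspaces, and to samples with selection
bias. For a general monotone link, a constant factor was previously known
only with Gaussian covariates. The proof combines an entropy decomposition
that controls the tails of a reweighted design with a semidefinite relaxation
of optimal transport that reduces the search for the index to subspaces of
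logarithmic dimension.
\end{abstract}

\noindent{\bf Keywords and phrases:} Agnostic learning; Dimension reduction;
Optimal transport; Oracle inequality; Single-index model.

\noindent{\bf Short title:} Approximation scheme for index models

\section{Introduction}

Regression data often contain many covariates, some discrete and some
long-tailed, and a response that obeys no simple model exactly. Let
$(X,Y)$ be one observation, with $X\in\R^p$. A common working model for
predicting $Y$ is the single-index function $f(x)=g(\beta^Tx)$, where
$\beta$ and the link $g$ are unknown. We make no assumption on the
conditional law of $Y$, and we judge a predictor by its risk
$\mathcal R(f)=E\,\ell(Y,f(X))$ under a convex loss $\ell$.

It is convenient to work with a larger class. Let $\G_k$ consist of the
Boolean combinations of $k$ halfspaces $\{x:w^Tx+b>0\}$, and put
\begin{equation}
\F_k=\big\{f:\R^p\to[0,1]\ :\ \{f>t\}\in\G_k\text{ for every }t\big\},
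\qquad \OPT=\inf_{f\in\F_k}\mathcal R(f).
\end{equation}
A single-index function with a monotone link belongs to $\F_1$. If the link
has $J$ monotone pieces, the function belongs to $\F_{2J}$. The question is
whether one can compute, in time polynomial in $p$ and $1/\eps$, a predictor
$\hat f$ with
\begin{equation}\label{goal}
\mathcal R(\hat f)\le C_{\rm app}\,\OPT+\eps ,
\end{equation}
and how small the constant $C_{\rm app}$ can be.

For a correctly specified model, the statistical theory goes back to
Ichimura (1993) and H\"ardle, Hall and Ichimura (1993), and efficient
algorithms for monotone Lipschitz links to Kalai and Sastry (2009). Under
misspecification the problem is harder. The value $C_{\rm app}=1$ is ruled
out by cryptographic assumptions, even for Gaussian covariates (Diakonikolas,
Kane and Ren, 2023). Gollakota et al.\ (2023) obtained a bound of order
$\OPT^{1/2}$. Zarifis et al.\ (2024) obtained \eqref{goal} for well-behaved
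continuous designs, with a constant that depends on slope bounds for the
link. Wang et al.\ (2025) reached an absolute constant for general monotone
links and Gaussian covariates. They noted that the problem for other designs
was open even for a known link. Ratios close to one are known for
homogeneous halfspaces under spherical or Gaussian designs (Daniely, 2015;
Diakonikolas et al., 2021), and are obtained for ReLU activations in the
recent preprint arXiv:2612.46328.

The closest work concerns binary responses. For log-concave designs,
Diakonikolas, Kane and Ma (2026) learn one halfspace in polynomial time with
a polylogarithmic factor in place of $C_{\rm app}$. They also attain
$1+\gamma$ over $\G_k$, but in time quasi-polynomial in $1/\eps$.
Diakonikolas, Iakovidis, Kane and Ma (2026) give a quasi-polynomial scheme
for designs that are smooth relative to a Gaussian. For the uniform law on
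$\{-1,1\}^p$ and one halfspace, Diakonikolas, Iakovidis and Ma (2026) attain
error $O(\OPT\log^5(1/\OPT))+\eps$ in polynomial time.

Here we prove \eqref{goal} in polynomial time with $C_{\rm app}=1+\gamma$,
for every fixed $\gamma$ and $k$. Apart from a mild condition on numerical
precision, the covariates only have to be independent with bounded kurtosis.
To our knowledge the result is new even for Gaussian covariates and a
monotone link, and even for one halfspace on the cube. From Diakonikolas,
Kane and Ma (2026) we take the general plan of boosting a learner for
reweighted designs and searching a subspace that captures the effect of the
reweighting. Their subspace has polylogarithmic dimension, which is the
source of the quasi-polynomial cost. We obtain logarithmic dimension by a
different construction, and we allow heavy tails and atoms.

Section 2 treats classification under a reweighted design, and Section 3
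turns the classifier into a regression estimator. Section 4 gives examples.
The conditions and all proofs are collected in the Appendix.

\section{Classification under a reweighted design}

Let $\mu$ be a law on $\R^p$ with independent coordinates. We observe
$(X,D)\sim\nu$, where $D\in\{-1,1\}$ and the law of $X$ is at most $K\mu$ as
a measure. The coordinates may be strongly dependent under $\nu$. Write
$\chi_G=2\cdot1_G-1$ and $L=\log(2pK)$. A quantity is \emph{polynomial} if
it is at most $e^{CL}$, and a subspace is \emph{small} if its dimension is at
most $CL$, for a constant $C$. Classifiers whose normals lie in a small
subspace can be searched exhaustively, to any fixed accuracy, in polynomial
time. A law is \emph{dominated} if its $X$-marginal is at most $e^{CL}\mu$
and it can be sampled in polynomial time. The procedure has three steps.

The first step controls the tails. Let $Z$ be $X$ rounded to the nearest
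point of $\mathbb Z^p$, and let $Z^{(t)}=(Z_i1\{|Z_i|>t\})_{i\le p}$. We call
a dominated law $\rho$ \emph{$\Lambda$-regular} if we are given a small
subspace $V_0$ such that
\begin{equation}\label{reg}
E(u^TX)^2\le\Lambda\|u\|^2,\qquad E(u^TZ^{(t)})^2\le\Lambda\|u\|^2/t
\qquad(u\perp V_0,\ t=1,2,4,\ldots),
\end{equation}
under both $\rho$ and $\mu$. Conditioning $\rho$ on an event of probability
$a$ replaces $\Lambda$ by $\Lambda/a$. We split almost all of $\nu$ into
polynomially many regular parts and treat each part separately.

The second step finds the directions in which a regular law $\rho$ differs
from $\mu$. Let $\tilde\rho$ and $\tilde\mu$ be the laws of $X-Z^{(t)}$ plus
independent $N(0,16t^2I)$ noise, under $\rho$ and $\mu$. Draw
$x_1,\ldots,x_n$ from $\tilde\rho$, and let $\hat m_a$ estimate the moment of
$\tilde\mu$ with multi-index $a$ to within $\iota$. We look for linear
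functionals $\cE_1,\ldots,\cE_n$ on the polynomials of degree at most $2m$ in
$\xi\in\R^p$ such that
\begin{equation}\label{sdp}
\begin{gathered}
\cE_i1=1,\qquad \cE_iP^2\ge0\quad(\deg P\le m),\\
\Big|\frac1n\sum_i\cE_i\xi^a-\hat m_a\Big|\le3\iota\quad(|a|\le2m),\qquad
\frac1n\sum_i\cE_i\|x_i-\xi\|^2\le C_0L .
\end{gathered}
\end{equation}
This semidefinite program relaxes the transport of $\tilde\rho$ to
$\tilde\mu$. The matrix
\begin{equation}\label{M}
M=\frac1n\sum_i\cE_i(x_i-\xi)(x_i-\xi)^T
\end{equation}
has trace $O(L)$, so its leading eigenspace is small. In the remaining
directions, $\rho$ and $\mu$ have nearly the same projections.

The third step grows a subspace $V$. Either the second step brings $V$ closer
to one of the unknown normals by a constant factor, or the residual indices
orthogonal to $V$ behave as independent noise and can be replaced by
constants. With discrete covariates an index can be nearly constant on much
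of the data, and a bounded number of such improvements does not suffice. We
therefore also add to $V$ the normals of thin slabs that carry most of the
mass.

\begin{theorem}\label{t1}
Fix $k$, $B$ and $\alpha\in(0,1)$, and assume conditions C1--C3 of the
Appendix. There is an algorithm that, given $\zeta\in(0,1)$, uses
$(2pK/\zeta)^C$ observations and operations, with $C=C(\alpha,k,B)$, and
returns $h:\R^p\to[-1,1]$ such that, with probability at least $1-\zeta$,
\[
E_\nu\{Dh(X)\}\ \ge\ \sup_{G\in\G_k}E_\nu\{D\chi_G(X)\}-\alpha .
\]
The function $h$ can be evaluated within the same time bound.
\end{theorem}

\begin{remark}
The first step is related to the entropy decompositions of Austin (2020) and
Eldan (2020). Our potential has an extra term that acts on rare values.
Moment relaxations are due to Lasserre (2001), among others, and were applied
to transport by Mula and Nouy (2024). Zahm et al.\ (2022) use functional
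inequalities for dimension reduction when gradients of the likelihood are
available. Iterative growth of a subspace appears in Chen, Klivans and Meka
(2021) and Diakonikolas et al.\ (2025). The separate treatment of large
weights follows Servedio (2007), and small-ball bounds for subspaces are used
on the cube by Diakonikolas, Iakovidis and Ma (2026). Our volume argument is
modelled on that of Awerbuch and Kleinberg (2008).
\end{remark}

\section{Regression and the oracle inequality}

We now return to $(X,Y)$. As in Langford, Oliveira and Zadrozny (2006), we
solve one weighted classification problem for each level of the prediction.
For an integer $q$ put
\[
\Delta_i(y)=\ell(y,i/q)-\ell(y,(i-1)/q),\qquad i=1,\ldots,q.
\]
At level $i$, let $D=1$ if $\Delta_i(Y)<0$ and $D=-1$ otherwise. Let $P_i$ be
the finite measure obtained by weighting the law of $(X,D)$ by
$|\Delta_i(Y)|$. The cost of a set $A$ is $c_i(A)=P_i\{\chi_A(X)\ne D\}$.

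Each problem is solved by agnostic boosting (Kalai and Kanade, 2009; Feldman,
2010). Start with the score $H=0$, and form the measure
\begin{equation}\label{Q}
Q=\omega(DH(X))\,P_i,\qquad \omega(s)=\min\{1,(1-s)_+\}.
\end{equation}
Stop if its mass is negligible. Otherwise apply Theorem \ref{t1} to the
normalized $Q$ to obtain $h$. If $h$ or $-\chi_{\{H>0\}}$ has a noticeable
positive correlation with $D$ under $Q$, add a small multiple of it to $H$
and repeat. If neither does, stop. With $A_i=\{H>0\}$ at termination, the
estimator is
\begin{equation}\label{fhat}
\hat f=\frac1q\sum_{i=1}^q1_{A_i}.
\end{equation}
The tuning constants are given in the proof.

\begin{theorem}\label{t2}
Fix $k$, $B$ and $\gamma\in(0,1]$, and assume C1--C4. For every
$\eps,\zeta\in(0,1)$, the estimator \eqref{fhat} can be computed and
evaluated with $\{2pK/(\eps\zeta)\}^C$ observations and operations, where
$C=C(\gamma,k,B)$. With probability at least $1-\zeta$,
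\[
\mathcal R(\hat f)\le(1+\gamma)\inf_{f\in\F_k}\mathcal R(f)+\eps .
\]
\end{theorem}

\begin{remark}
For squared loss, the response and the competitors may be unbounded if
$EY^4\le M_4$. Clip both to $[-b,b]$, and let $\bar Y$ be the clipped
response. Clipping does not increase a competitor's loss and keeps its level
sets in $\G_k$. Apply Theorem \ref{t2} after rescaling, and use
\[
E(Y-\hat f)^2\le(1+\gamma)E(\bar Y-\hat f)^2+(1+1/\gamma)M_4/b^2 .
\]
With $b^2=2M_4/(\gamma\eps)$ this gives the ratio $(1+\gamma)^2$ and additive
error $3\eps$, at a cost that is also polynomial in $M_4$.
\end{remark}

\begin{remark}
The predictor $\hat f$ need not itself have index form, unlike that of Wang
et al.\ (2025). As in the works cited above, the factor $1+\gamma$ multiplies
the whole risk, including noise. The exponent $C$ is large and we have not
tried to bound it, so the theorem settles a question of complexity and does
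not supply a practical method. General log-concave designs and product
designs with unbounded kurtosis are not covered.
\end{remark}

\section{Examples}

Example 1. Let the covariates be independent, each being normal, exponential,
Student with five degrees of freedom, or Bernoulli with success probability
bounded away from zero and one. The types may be mixed and need not be known.
Theorem \ref{t2} applies with $K=1$ and $k=2J$ to all functions $g(\beta^Tx)$
whose link has at most $J$ monotone pieces. These include step functions and
the links $|s|$ and $s^2$. No bound on $\|\beta\|$ or on the slope of $g$
enters.

Example 2. Consider a ReLU network with $s$ hidden units and any depth. Order
the units so that each depends only on earlier ones. The input of the $j$th
unit is one of at most $2^{j-1}$ affine functions, chosen by the earlier
activations, and the output is one of at most $2^s$. Every level set
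therefore lies in $\G_k$ with $k=2^{s+1}$, and Theorem \ref{t2} applies for
fixed $s$, whatever the weights.

Example 3. Take $Y\in\{0,1\}$ and $\ell(y,t)=|y-t|$. Predicting $1$ with
probability $\hat f(X)$ has error at most $(1+\gamma)\OPT+\eps$, where $\OPT$
is at most the error of the best Boolean function of $k$ halfspaces. On the
cube this replaces the factor $\log^5(1/\OPT)$ by $1+\gamma$ and extends the
bound from one halfspace to $k$.

Example 4. Suppose that a unit from a population with covariate law $\mu$
enters the study through an unknown mechanism, which may depend on $X$ and
$Y$, with overall probability at least $1/K$. Given unlabelled draws from the
population, Theorem \ref{t2} applies to the risk among the selected units.
The selection affects the running time polynomially and does not affect the
ratio.

\appendix
\begin{center}\Large\sc Appendix\end{center}
\renewcommand{\theequation}{A.\arabic{equation}}
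\setcounter{equation}{0}

The theorems use the following conditions.
\begin{itemize}
\item C1. Under $\mu$ the coordinates are independent, $\Var(X_i)\ge1$ and
$EX_i^4\le B$.
\item C2. Under $\mu$ each coordinate either has a density bounded by
$2^{Bp}$ or takes values in an arithmetic progression of step at least
$2^{-Bp}$.
\item C3. The law of the observed $X$ is at most $K\mu$, with $K$ known, and
independent draws from $\mu$ are available.
\item C4. The loss $\ell(y,t)$ is nonnegative, convex and $2$-Lipschitz in
$t\in[0,1]$, and can be evaluated at unit cost.
\end{itemize}
{\bf Remark.} Independent covariates with bounded kurtosis satisfy C1 after
standardization from a pilot sample, which leaves $\F_k$ unchanged. Condition
C2 only limits the numerical precision needed. If $X\sim\mu$, then C3 holds
with $K=1$.

\medskip
\noindent\textit{Conventions.} We count arithmetic operations on real
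numbers. Generating normal and uniform variables and computing spectral
decompositions are treated as polynomial-time primitives. ``Compute'' means
compute in polynomial time. Constants do not depend on $p$ or $K$. We write
$\Pi_V$ for the orthogonal projection on $V$, $d(w,V)$ for Euclidean distance,
and $H_2$ for the binary entropy in nats.

Reweighted laws are sampled by rejection, and every estimate uses a fresh
sample. Each estimate has the stated accuracy except with probability
$\zeta'$, at cost $(e^L/\zeta')^C$. The number of estimates is bounded by a
polynomial that does not depend on $\zeta'$. We take $\zeta'=\zeta e^{-C'L}$
and argue on the event that all of them succeed.

We use three standard facts. First, by C1 and the Berry--Esseen theorem,
every unit vector $u$ and interval $I$ satisfy
\begin{equation}\label{BE}
\mu(u^TX\in I)\le C_B(|I|+\|u\|_\infty),
\end{equation}
where $C_B$ depends only on $B$.

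Second, a law $P$ with density $e^{-U}$ and $\nabla^2U\succeq\kappa_0I$
satisfies $W_2^2(P',P)\le2\,\KL(P'\|P)/\kappa_0$ for all $P'$, where $W_2$ is
the quadratic Wasserstein distance (Talagrand, 1996; Otto and Villani, 2000).
Let $P_0$ be a product law on $[-a,a]^p$ and $\sigma=2a$. For
$P=P_0*N(0,\sigma^2I)$ we have $\nabla^2U=\sigma^{-2}I-\sigma^{-4}\Sigma$,
where the posterior covariance $\Sigma$ is diagonal and at most $a^2I$. Hence
$P_1\le K'P_0$ implies
\begin{equation}\label{T2}
W_2^2\big(P_1*N(0,4a^2I),\,P_0*N(0,4a^2I)\big)\le11a^2\log K'.
\end{equation}

Third, let $\G_s(V)$ consist of the Boolean combinations of $s$ halfspaces
with normals in $V$. For small $V$ and fixed $s$ it has VC dimension $O(L)$.
For fixed $\eta$ we can compute an $\eta$-cover of it in the distance
$\nu(E\triangle E')$. To do so, draw $n=C\{L+\log(1/\zeta')\}$ points, which
estimate all these distances to within $\eta/2$. List the halfspace
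dichotomies of the sample by $2^n$ linear programs, form their Boolean
combinations, and keep a maximal empirically $\eta/2$-separated family. By
the packing bound of Haussler (1995), its size is $e^{O(L)}$ whatever the
value of $n$. A linear program with $O(n)$ variables and constraints is
solved exactly in $2^{O(n)}$ operations by enumerating active sets.

\begin{lemma}\label{part}
Let $\nu$ be dominated and fix $\alpha>0$. One can compute polynomially many
functions $\omega_j(x)\ge0$, each evaluable in polynomial time, such that
$\sum_j\omega_j\le1$, $E_\nu\sum_j\omega_j\ge1-\alpha$ and
$E_\nu\omega_j\ge e^{-CL}$, and each law $\omega_j\nu/E_\nu\omega_j$ is
$\Lambda$-regular. The constant $\Lambda$ depends only on $B$.
\end{lemma}

\noindent\textit{Proof.} Choose a polynomial $q\ge p$ such that the event
$\max_i|Z_i|>q$ has probability at most $\min(\alpha,1)/2$ under both $\nu$
and $\mu$, and discard this event. It suffices to treat a law $\nu\le K'\mu$
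carried by its complement, with $K'$ polynomial, and to find one regular law
$\rho$ with $f=d\rho/d\nu\le2W$. Here $W$ is a polynomial determined by $K'$,
$p$ and $q$, and $f$ must be computable up to normalization. Indeed, we can
then remove from $\nu$ a multiple of $f\nu$ between $f\nu/(4W)$ and
$f\nu/(2W)$, and repeat on the normalized remainder. We continue only if the
remaining mass exceeds $\alpha/4$, and stop only if it is below $\alpha/2$.
This takes $O(W)$ rounds, all with the same $K'$.

\emph{The potential.} Put $\iota=1/(10pq^5)$. For $|z|\le q$, estimate
$\mu(Z_i=z)$ to within $\iota$, add $2\iota$, and normalize. The resulting
probabilities satisfy
\[
\pi_{iz}\ge\iota/2,\qquad \mu(Z_i=z)\le(1+1/p)\pi_{iz},\qquad
\sum_zz^4\pi_{iz}\le C(B).
\]
For $\rho\ll\nu$ write $r_{iz}=\rho(Z_i=z)$, and put $L_0=\log(eK')$.
Superadditivity of relative entropy with respect to a product law gives
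\begin{equation}\label{super}
\sum_i\KL(r_{i\cdot}\|\pi_{i\cdot})\le\KL(\rho\|\nu)+L_0 .
\end{equation}
Let $\kl(r,\pi)=r\log(r/\pi)-r+\pi$ and $\tau_{iz}=\pi_{iz}^{4/5}$. Define
\[
\psi_{iz}(r)=\tfrac1{10}\kl(r,\pi_{iz})+\kl(r,\tau_{iz})1\{r>\tau_{iz}\},
\qquad \Phi(\rho)=\sum_{i,z}\psi_{iz}(r_{iz})-\KL(\rho\|\nu).
\]
The function $\psi_{iz}$ is convex and continuously differentiable. Its
second derivative is $0.1/r$ below $\tau_{iz}$ and $1.1/r$ above. For
$r\le1$ we have $\log(r/\tau_{iz})\le\frac45\log(r/\pi_{iz})$. Integrating
from $\tau_{iz}$ shows that $\psi_{iz}(r)\le0.9\,\kl(r,\pi_{iz})$. By
\eqref{super},
\begin{equation}\label{pot}
\Phi(\rho)\le0.9L_0-0.1\,\KL(\rho\|\nu).
\end{equation}
We start from $\rho=\nu$, where $\Phi\ge0$, and increase $\Phi$ in each round.
In particular $\KL(\rho\|\nu)\le9L_0$ throughout. We also keep $f\le2W$ at the
start of each round, so that $\Phi$ and all probabilities under $\rho$ can be
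estimated to inverse-polynomial accuracy.

\emph{Tilting.} Using estimates, label each pair $(i,z)$ light or heavy and
choose $v_{iz}$ so that
\[
\text{light: } r_{iz}\le3\tau_{iz},\ v_{iz}=30\tau_{iz};\qquad
\text{heavy: } r_{iz}\ge2\tau_{iz},\
\frac{r_{iz}}{1.1}\le v_{iz}\le\frac{r_{iz}}{1.09}.
\]
Then $v_{iz}\ge\iota/2$. Consider additive functions
$\phi=\sum_{i,z}\phi_{iz}1\{Z_i=z\}$. An estimated top eigenvalue either
certifies that
\begin{equation}\label{stop}
\Var_\rho(\phi)\le1.05\sum_{i,z}\phi_{iz}^2v_{iz}\qquad\text{for all }\phi,
\end{equation}
in which case we stop, or yields $\phi$ with $\sum\phi_{iz}^2v_{iz}=1$ and
$s=\Var_\rho(\phi)\ge1.03$.

In the second case put $\lambda=10^{-4}(\iota/2)^{1/2}/p$, so that
$|\lambda\phi|\le10^{-4}$. Let $\rho^\pm$ be the laws proportional to
$(1\pm\lambda\phi)\rho$. Their mixture with weights
$(1\pm\lambda E_\rho\phi)/2$ is $\rho$. Under $\rho^\pm$, the probability
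$r_{iz}$ changes by $\pm\lambda c_{iz}/(1\pm\lambda E_\rho\phi)$, where
$c_{iz}=\Cov_\rho(\phi,1\{Z_i=z\})$. This is a relative change of less than
$3\cdot10^{-4}$. Average the Taylor expansions with the mixture weights, so
that the first-order terms cancel. The term $\KL(\rho\|\nu)$ increases by at
most $1.001\lambda^2s/2$. The sum $\sum\psi_{iz}$ increases by at least
\[
0.999\,\frac{\lambda^2}2\sum_{i,z}\frac{c_{iz}^2}{v_{iz}}
\ge0.999\,\frac{\lambda^2}2\Big(\sum_{i,z}c_{iz}\phi_{iz}\Big)^2
=0.999\,\frac{\lambda^2s^2}2 .
\]
One of $\rho^\pm$ thus increases $\Phi$ by at least $\lambda^2/100$. We choose
the one with the larger estimated potential and gain at least
$\lambda^2/200$.

\emph{Trimming.} Next we delete the set $\{f>W'\}$, where $W'\in[W,1.1W]$
allows for the estimated normalization. Write $\rho=(1-a)\rho_0+a\rho_1$,
with $\rho_1$ carried by the deleted set, and suppose $a>0$. Then
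$\KL(\rho_1\|\nu)\ge\log W$ and
\[
\KL(\rho\|\nu)=(1-a)\KL(\rho_0\|\nu)+a\KL(\rho_1\|\nu)-H_2(a).
\]
Hence $a\le(9L_0+1)/\log W$. Put $A=0.1\log W-0.9L_0$. By the convexity of
$\psi_{iz}$ and by \eqref{pot} for $\rho_1$,
\[
(1-a)\Phi(\rho_0)\ge\Phi(\rho)+aA-a\log(e/a)\ge\Phi(\rho)-e^{-A}.
\]
Since $\lambda$ does not depend on $W$, a polynomial $W$ ensures $a\le1/4$ and
$e^{-A}\le\lambda^2/400$. Replacing $\rho$ by $\rho_0$ restores $f\le2W$, and
the whole round gains at least $\lambda^2/400$. By \eqref{pot}, we reach
\eqref{stop} after polynomially many rounds.

\emph{Regularity.} Applying \eqref{stop} to one indicator shows that every
heavy pair has $1-r_{iz}\le1.05/1.09$, and so $r_{iz}\ge1/28$. Choose a set
$I$ that contains every $i$ with $\KL(r_{i\cdot}\|\pi_{i\cdot})\ge2$ and no
$i$ for which this quantity is below $1$. By \eqref{super}, $|I|\le10L_0$. A
heavy pair with $i\notin I$ has $r_{iz}\log(1/\pi_{iz})\le2+\log2$, so its
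$\pi_{iz}$ is bounded below. Thus $v_{iz}\le C\pi_{iz}^{4/5}$ for all
$i\notin I$ and all $z$. H\"older's inequality gives, for integers $t\ge0$,
\[
\sum_{|z|>t}z^2\pi_{iz}^{4/5}\le\Big(\sum_zz^4\pi_{iz}\Big)^{4/5}
\Big(\sum_{|z|>t}z^{-6}\Big)^{1/5}\le\frac{C(B)}{1+t}.
\]
By \eqref{stop}, $\Var_\rho(u^TZ^{(t)})\le C(B)\|u\|^2/(1+t)$ whenever $u$
vanishes on $I$. The case $t=0$ covers $Z$ itself.

For the rounding error, \eqref{T2} with $a=1/2$ gives
$\Cov_\rho(X-Z)\preceq\frac52I_p+2M_0$. Here $M_0$ is the second moment matrix
of the displacement in an optimal coupling, and it has trace $O(L)$. So only
$O(L)$ eigenvalues of $\Cov_\rho(X-Z)$ exceed $3$. Estimate this matrix to
within $1$ in operator norm. Let $V_0$ be spanned by the estimated
eigenvectors with eigenvalue above $4$, by the coordinate vectors indexed by
$I$, and by estimates, accurate to $1/q$ in norm, of the means of $X$ and of
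$Z^{(t)}$ under $\rho$ and $\mu$, for the $O(L)$ powers of two $t\le q$. This
subspace is small, and the variance bounds give \eqref{reg} under $\rho$,
where $Z^{(t)}=0$ for $t>q$. Under $\mu$, \eqref{reg} follows from C1, since
$\|E_\mu Z^{(t)}\|^2\le C(B)p/t^6$ for $t>q$. \hfill$\square$

\begin{lemma}\label{trans}
Let $\rho$ be $\Lambda$-regular and fix $T,\eta>0$. One can compute a small
subspace $N\perp V_0$ such that, for all $v\perp V_0$ with $\|v\|\le T$,
\[
\big|E_\rho e^{\mathrm iv^TX}-E_\mu e^{\mathrm iv^TX}\big|
\le\eta+2\Lambda^{1/2}\|\Pi_Nv\| .
\]
\end{lemma}

\noindent\textit{Proof.} By \eqref{reg}, both characteristic functions are
$\Lambda^{1/2}$-Lipschitz on $V_0^\perp$. It therefore suffices to treat
$v\perp V_0+N$. Choose a power of two $t$ with $2T(\Lambda/t)^{1/2}\le\eta/2$.
Replacing $X$ by $X-Z^{(t)}\in[-2t,2t]^p$ changes the difference by at most
$\eta/2$. Put $\eta'=(\eta/4)e^{-8t^2T^2}$. After dividing by the
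characteristic function of the added noise, it remains to show that those of
$\tilde\rho$ and $\tilde\mu$ differ by at most $2\eta'$ at $v$.

By \eqref{T2}, the sample can be extended to independent pairs $(x_i,\xi_i)$
with $\xi_i\sim\tilde\mu$ and $E\|x_i-\xi_i\|^2=O(L)$. For fixed $m$,
inverse-polynomial $\iota$ and a large polynomial $n$, Chebyshev's inequality
shows that evaluation at the points $\xi_i$ satisfies the second line of
\eqref{sdp} with $2\iota$ and $C_0L/2$, for a suitable constant $C_0$. Replace
each evaluation by the expectation under a normal law centred at $\xi_i$ with
inverse-polynomial variance. All inequalities in \eqref{sdp}, including the
semidefinite ones, then hold with inverse-polynomial slack. The feasible set
is polynomially bounded, because the diagonal entries of the moment matrices
are nonnegative and have polynomially bounded averages. The ellipsoid method
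therefore finds a feasible point in polynomial time. The matrix \eqref{M} is
positive semidefinite with trace at most $C_0L$.

Fix $\theta\in\R$, and let $P$ be the Taylor polynomial of degree $2m-1$ of
$\cos(s+\theta)$ at $s=0$. For all real $y,s$ and all $\lambda>0$,
\[
\frac\lambda2+\frac{(y-s)^2}{2\lambda}+\frac{s^{2m}}{(2m)!}
\pm\{\cos(y+\theta)-P(s)\}\ge0 .
\]
A nonnegative polynomial in the single variable $s$ is a sum of squares. We
may thus put $y=v^Tx_i$ and $s=v^T\xi$, apply $\cE_i$, average over $i$, and
optimize in $\lambda$. With $\bar\cE=n^{-1}\sum_i\cE_i$ this yields
\begin{equation}\label{sos}
\Big|\frac1n\sum_i\cos(v^Tx_i+\theta)-\bar\cE P(v^T\xi)\Big|
\le(v^TMv)^{1/2}+\frac{\bar\cE(v^T\xi)^{2m}}{(2m)!}.
\end{equation}
Replacing $\bar\cE$ by $E_{\tilde\mu}$ costs $O(\iota p^m)$. By \eqref{reg}
and Hoeffding's inequality, $E_{\tilde\mu}(v^T\xi)^{2m}\le(Cm)^m$, with $C$
independent of $m$. Hence both the last term of \eqref{sos} and the error in
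replacing $P$ by the cosine are small for a large constant $m$. By
symmetrization and contraction, the empirical characteristic function has
expected error $O\{(1+T^2E\|x_1\|^2)^{1/2}n^{-1/2}\}$ in the supremum norm on
$\|v\|\le T$. Choose $m$, then $\iota$, then $n$, and maximize over $\theta$.
The two characteristic functions differ by at most $(v^TMv)^{1/2}+\eta'$.

Let $N$ be spanned by the eigenvectors of $\Pi_{V_0^\perp}M\Pi_{V_0^\perp}$
with eigenvalue at least $(\eta'/T)^2$. It is small by the trace bound, and
$v^TMv\le\eta'^2$ for $v\perp V_0+N$ with $\|v\|\le T$. \hfill$\square$

\medskip
For an affine function $S(x)=w^Tx+b$, write $S^V(x)=(\Pi_Vw)^Tx+b$.

\begin{lemma}\label{dich}
Let $(X,D)$ have a $\Lambda$-regular law $\nu$, let $V\supseteq V_0$ be small,
and fix $\eta>0$. One can compute a polynomial list $\mathcal N(V)$ of small
subspaces such that any affine functions $S_j=w_j^Tx+b_j$, $j\le k$, satisfy
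one of the following.
\begin{itemize}
\item[(a)] For some $N\in\mathcal N(V)$ and some $j$ with $w_j\notin V$, we
have $d(w_j,V+N)\le(1-c)\,d(w_j,V)$.
\item[(b)] For each $j$ with $w_j\notin V$, the unit vector
$u_j=\Pi_{V^\perp}w_j/d(w_j,V)$ has $\|u_j\|_\infty\le\eta$. Moreover, the law
of $(D,(1\{S_j(X)>0\})_{j\le k})$ changes by at most $\eta$ in total variation
when $X$ is replaced by $\Pi_VX+\Pi_{V^\perp}X'$, where $X'\sim\mu$ is
independent of $(X,D)$.
\end{itemize}
The constant $c>0$ depends only on $\eta$, $k$, $\Lambda$ and $B$.
\end{lemma}

\noindent\textit{Proof.} Let $h\le\eta$ be a small constant with $1/h$ an
integer. Put $n_0=(2h^{-2}+1)^k$ and $\eta_1=h/n_0$. There is
$\eta_2\in(0,h]$ with the following property. Suppose that the characteristic
functions of two laws on $\R^r$, $r\le k$, differ by at most $\eta_2$ on
$\{\|y\|_1\le1/\eta_2\}$. Suppose that each marginal of the second law has
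second moment at most $\Lambda$ and gives every interval $I$ mass at most
$C_B(|I|+\eta_2)$. Then the two laws differ by at most $\eta_1/2$ on every
rectangle. If not, take counterexamples with $\eta_2\to0$. Along a
subsequence, the second laws converge weakly to a law with atomless
marginals. The first laws have the same limit by L\'evy's theorem. Both
convergences are uniform on rectangles by P\'olya's theorem, which is a
contradiction.

Compute an $\eta_1/8$-cover of $\G_{2k}(V)$. Consider the events
$\{X\in\hat E,D=s\}$ with $\hat E$ in the cover and $s=\pm1$. Retain all those
of probability at least $\eta_1/2$ and none of probability below $\eta_1/4$.
The corresponding conditional laws are $4\Lambda/\eta_1$-regular. Apply Lemma
\ref{trans} to each, with $T=1/\eta_2$ and accuracy $\eta_2/2$. The list
$\mathcal N(V)$ consists of the resulting subspaces and the $p$ coordinate
axes.

Choose $\eta_3\le\eta_2$ with $2(4\Lambda/\eta_1)^{1/2}T\eta_3\le\eta_2/2$. If
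$\|\Pi_Nu_j\|>\eta_3$ for some $N$ and $j$, then (a) holds with
$1-c=(1-\eta_3^2)^{1/2}$. Assume the contrary. The coordinate axes give
$\|u_j\|_\infty\le\eta_2$. Let $U=(u_j^TX)_j$ and $U'=(u_j^TX')_j$, indexed by
the $j$ with $w_j\notin V$. Apply Lemma \ref{trans} with $v=\sum_jy_ju_j$, and
use \eqref{BE}. Given any retained event, the law of $U$ is within $\eta_1/2$
of that of $U'$ on rectangles. Consequently, for every $E\in\G_{2k}(V)$,
$s=\pm1$ and rectangle $R$,
\begin{equation}\label{ind}
\big|P(X\in E,D=s,U\in R)-P(X\in E,D=s,U'\in R)\big|\le\eta_1 .
\end{equation}
Indeed, replacing $E$ by its neighbour in the cover costs at most $\eta_1/4$,
and if the resulting event was not retained, both terms are below $\eta_1/2$.

For $w_j\notin V$ let $T_j=S_j^V(X)/d(w_j,V)$. The two indicators to be
compared are $1\{T_j+U_j>0\}$ and $1\{T_j+U_j'>0\}$. Obtain $\bar T_j$ by
clipping $T_j$ to $[-1/h,1/h]$ and rounding down to a multiple of $h$. The
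values of the $\bar T_j$, together with the indicators $1\{S_j>0\}$ for
$w_j\in V$, partition $\R^p$ into at most $n_0$ sets from $\G_{2k}(V)$.

Replacing $T_j$ by $\bar T_j$ changes the first indicator only if
$|U_j|\ge1/h$ or $|\bar T_j+U_j|\le h$, and likewise for $U_j'$. For $U_j'$
this has probability at most $\Lambda h^2+3C_Bh$, by \eqref{reg} and
\eqref{BE}. For $U_j$ the bound increases by at most $2n_0\eta_1=2h$, by
\eqref{ind}. After the replacement, each pattern of indicators is a rectangle
in $U$ on each set of the partition. By \eqref{ind}, the two joint laws are
then within $2^kh$ in total variation. The total error is $O(h)$, and (b)
follows for small $h$. \hfill$\square$

\begin{lemma}\label{thin}
There is $\kappa=\kappa(B)\in(0,1/4)$ with the following property. Let $\rho$
be dominated. Suppose that $\rho(|w_j^TX+b_j|>\kappa)\le\kappa$ for
$j=1,\ldots,m$, and that each $w_j$ is at distance at least $1$ from the span
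of the others. Then $m=O(L)$.
\end{lemma}

\noindent\textit{Proof.} Let $X,X'$ be independent with law $\mu$, and let
$\Pi$ be an orthogonal projection of rank $r$. We first show that
\begin{equation}\label{ball}
P\{\|\Pi(X-X')\|\le c_1r^{1/2}\}\le C_1e^{-c_1r},
\end{equation}
where $c_1$ and $C_1$ depend only on $B$. Write $X_i-X_i'=\epsilon_iA_i$, with
$A_i\ge0$ and independent random signs $\epsilon_i$. By C1 and the
Paley--Zygmund and Markov inequalities, there are constants $a,a'>0$ with
$P(1\le A_i\le a)\ge a'$. Let $I=\{i:1\le A_i\le a\}$. Chernoff's bound gives
$\sum_{i\in I}\Pi_{ii}\ge a'r/2$ except with probability $e^{-a'r/8}$. Given
such $(A_i)$ and the signs outside $I$, the norm in \eqref{ball} is a convex
$a$-Lipschitz function of the remaining signs, with second moment at least
$a'r/2$. Such a function deviates from its median by $y$ or more with
probability at most $4\exp\{-y^2/(16a^2)\}$ (Talagrand, 1995). This proves
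\eqref{ball}.

By Markov's inequality, with $\rho$-probability at least $1/2$ the point $X$
lies outside at most $2\kappa m$ of the $m$ slabs. So some
$m'=m-\lfloor2\kappa m\rfloor$ of the slabs have an intersection $E$ with
$\mu(E)\ge\frac12e^{-CL-mH_2(2\kappa)}$. Let $W$ be the matrix whose rows are
their normals. The diagonal entries of $(WW^T)^{-1}$ are the inverse squared
distances of the rows from the spans of the other rows. Hence
$\mathrm{tr}(WW^T)^{-1}\le m'$, and $r\ge m'/2\ge m/4$ singular values of $W$
are at least $2^{-1/2}$. Let $\Pi$ project on the corresponding right singular
vectors. For $x,x'\in E$,
\[
\|\Pi(x-x')\|^2\le2\|W(x-x')\|^2\le16\kappa^2r.
\]
If $4\kappa\le c_1$, then \eqref{ball} gives $\mu(E)^2\le C_1e^{-c_1m/4}$.
Choose $\kappa$ so that also $H_2(2\kappa)\le c_1/16$, and compare the two
bounds on $\mu(E)$. \hfill$\square$

\begin{lemma}\label{close}
Let $\rho$ be $\Lambda$-regular, and let $R\ge1$ with $\log R$ polynomial. One
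can compute a small subspace $V(\rho)$ such that
\[
\rho\{|w^TX+b|>\delta\,d(w,V(\rho))\}\ge\delta
\]
for all $b$ and all $w$ with $\|w\|\le1$ and $d(w,V(\rho))\ge1/R$. The
constant $\delta\in(0,1)$ depends only on $\Lambda$ and $B$.
\end{lemma}

\noindent\textit{Proof.} Call $w$ \emph{thin} if $\|w\|\le4Rp^{1/2}$ and
$\rho(|w^TX+b|>\kappa)\le\kappa$ for some $b$. We maintain a family of thin
vectors, initially empty, and let $V$ be its span together with $V_0$. Whenever
the search below finds a thin vector at distance at least $2$ from $V$, we
insert it. Then, as long as some member is at distance less than $1$ from the
span of $V_0$ and the other members, we delete one such member. By Lemma
\ref{thin}, only $O(L)$ members remain.

Consider the volume spanned by the projections of the members on $V_0^\perp$,
with value $1$ for the empty family. An insertion at least doubles it, and a
deletion increases it. It never exceeds $(4Rp^{1/2})^{O(L)}$, so there are
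polynomially many insertions. When the search fails, we return $V(\rho)=V$.

Choose $\theta\le1/4$ with $64\Lambda\theta^2\le\kappa^3/8$. Put
$\eta=1/\{4(1+C_B)\}$ and $\delta=\min\{\kappa/8,\theta/(8C_B)\}$. Use Lemma
\ref{dich} with $k=2$ and a constant label to build a tree with root $V$, in
which the children of $V'$ are the spaces $V'+N$, $N\in\mathcal N(V')$. Its
depth is a constant $t_0$ with $(1-c)^{t_0}\le\theta$. At each node $V'$, draw
$C\{L+\log(1/\zeta')\}$ points $x_i$ from $\rho$, so that the probabilities of
all slabs with normal in $V'$ are estimated to within $\kappa/4$. For every
subset containing a fraction at least $1-\kappa/2$ of these points, and every
$z$ in a $1/4$-net of the unit sphere of $V'\cap V^\perp$, test the linear
constraints
\begin{equation}\label{lp}
w'\in V',\qquad z^Tw'\ge2,\qquad |w'^Tx_i+b'|\le\kappa\ \text{ on the subset},
\end{equation}
with the coordinates of $w'$ in an orthonormal basis of $V'$ bounded by $4R$
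in absolute value. This takes polynomial time. Any solution is thin and
satisfies $d(w',V)\ge2$.

It remains to show that the search succeeds if the conclusion fails for $V$.
After scaling, there is then $S=w^Tx+b$ with $d(w,V)=1$, $\|w\|\le R$ and
$\rho(|S|>\delta)<\delta$. At a node with $d(w,V')>\theta$, apply Lemma
\ref{dich} to $S-\delta$ and $-S-\delta$. Alternative (b) and \eqref{BE} would
give
\[
\rho(|S|\le\delta)\le\eta+C_B(2\delta/\theta+\eta)\le1/2,
\]
which is false. So (a) holds at every such node, and some node has
$d(w,V')\le\theta$. At that node put $w'=4\Pi_{V'}w$ and $b'=4b$. Then
$\|w'\|\le4R$ and $d(w',V)\ge4(1-\theta)\ge3$, so $z^Tw'\ge2$ for some $z$ in
the net. Since $w-\Pi_{V'}w\perp V_0$, \eqref{reg} gives
\[
\rho(|w'^TX+b'|>\kappa)\le\delta+64\Lambda\theta^2/\kappa^2\le\kappa/4 .
\]
Thus $(w',b')$ solves one of the systems \eqref{lp}. \hfill$\square$

\begin{lemma}\label{margin}
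For $\eta\in(0,1)$ let $\varrho=\exp[-Cp\{p+\log(1/\eta)\}]$, with $C=C(B)$
large. For every halfspace there is $S=w^Tx+b$ with $\|w\|\le1$ such that,
outside an event of $\mu$-probability at most $\eta$, the halfspace agrees
with $\{S>0\}$ and $|S|>\varrho$.
\end{lemma}

\noindent\textit{Proof.} Obtain $\bar X$ by rounding the continuous
coordinates to multiples of $h=\eta2^{-Bp}/(6p)$. Given an affine $S$, let $a$
be its largest absolute weight on a continuous coordinate. If $a=0$, then
$S(X)=S(\bar X)$. If $a>0$, then $|S(X)-S(\bar X)|\le pha$, while C1 and C2
give $\mu(|S(X)|\le pha)\le\eta/3$. In both cases, except with probability
$\eta/3$, the two values have the same sign and $|S(\bar X)|\le2|S(X)|$.

Except with probability $\eta/3$, we also have $\|\bar X\|_\infty\le Cp/\eta$.
After a coordinatewise affine change of variables, the possible values of
$\bar X$ in this box are integer vectors whose entries have
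$O\{p+\log(1/\eta)\}$ bits. The given halfspace cuts this finite set in the
same way as an affine function of absolute value at least $1$ on the set. By
Cramer's rule, the latter can be chosen with coefficients of size at most
$\exp[O(p\{p+\log(1/\eta)\})]$. The lower bounds on the steps preserve this
order in the original variables. Apply the first paragraph to both affine
functions, and divide the new one by $\max(1,\|w\|)$. \hfill$\square$

\medskip
\noindent\textit{Proof of Theorem \ref{t1}.} First suppose that $\nu$ is
$\Lambda$-regular. We show how to compute a member of $\G_k$ whose
misclassification probability is within $\alpha$ of the infimum.

Put $a=\alpha/(10k)$. Let $\delta$ be the constant of Lemma \ref{close} for
$4\Lambda/a$, and put $a_1=\delta a/8$ and $A=\max\{1,(\Lambda/a_1)^{1/2}\}$.
Take $\varrho$ from Lemma \ref{margin}, with $\eta$ an inverse polynomial so
small that the exceptional event has $\nu$-probability at most $a$. Put
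$R=A/\varrho$. Let $c$ be the constant of Lemma \ref{dich} for accuracy $a$,
and choose an integer $r$ with $3A(1-c)^r\le\delta$.

Build a tree with root $V_0$ and constant depth
$k\lceil1+4(r+1)/(\delta a)\rceil$. At a node $V$, compute an $a_1$-cover of
$\G_2(V)$. Retain all its sets of probability at least $a/2$ and none of
probability below $a/4$. The children of $V$ are the spaces
\begin{equation}\label{child}
V+N+V(\nu(\cdot\mid X\in E)),\qquad N\in\mathcal N(V),\quad E\text{ retained}.
\end{equation}
There are polynomially many nodes, and all are small. Compute an $a$-cover of
$\G_k(V)$ at every node, estimate the errors of all these sets to within $a$,
and return the best.

Fix a competitor in $\G_k$. By Lemma \ref{margin}, at a cost $ka$ in its error
we may assume that it is a Boolean function of the indicators $1\{S_j>0\}$,
where $\|w_j\|\le1$ and $\nu(|S_j|\le\varrho)\le a$. Write $d_j=d(w_j,V)$. By
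\eqref{reg},
\begin{equation}\label{cheb}
\nu(|S_j-S_j^V|>Ad_j)\le a_1 .
\end{equation}
Call $j$ \emph{resolved} at $V$ if $\nu(|S_j|\le Ad_j)\le a$. It then stays
resolved at all descendants, and replacing $S_j$ by $S_j^V$ changes the
indicator with probability at most $2a$. Make this replacement for the
resolved indices, and apply Lemma \ref{dich}.

Suppose that (a) holds. Its index $j$ is unresolved, because the replaced
normals lie in $V$. Let $E$ be a member of the cover within $a_1$ of
$\{|S_j^V|\le2Ad_j\}$. By \eqref{cheb},
\[
\nu(E)\ge a-2a_1\ge a/2,\qquad \nu(E\cap\{|S_j|>3Ad_j\})\le2a_1 .
\]
Move to the child \eqref{child} given by $N$ and $E$, and charge the move to
$j$. The new distance satisfies $d_j'\le(1-c)d_j$. If $j$ is still unresolved,
then $d_j'>1/R$. The distance from $w_j$ to $V(\nu(\cdot\mid X\in E))$ is at
least $d_j'$, so Lemma \ref{close} yields
\begin{equation}\label{ring}
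\nu(\delta d_j'<|S_j|\le3Ad_j)\ge\delta a/2-2a_1=\delta a/4 .
\end{equation}
By the choice of $r$, the intervals in \eqref{ring} for two moves charged to
$j$ are disjoint if at least $r$ other such moves lie between them. Hence at
most $1+4(r+1)/(\delta a)$ moves are charged to $j$. The path therefore
reaches a node $V$ of the tree at which (b) holds.

At that node, replacing $X$ by $\Pi_VX+\Pi_{V^\perp}X'$ increases the error by
at most $a$. Some fixed value of $X'$ does at least as well as the average,
and it defines a member of $\G_k(V)$. Including the cover and the selection,
the total excess error is at most $ka+2ka+a+a+2a\le\alpha$.

For general $\nu$, apply Lemma \ref{part} with $\alpha/3$. On each part,
compute $G_j$ as above with accuracy $\alpha/3$, and put
$h=\sum_j\omega_j\chi_{G_j}$. For every $G\in\G_k$,
\[
E_\nu(Dh)\ge E_\nu\Big(D\chi_G\sum_j\omega_j\Big)-\frac{2\alpha}3
\ge E_\nu(D\chi_G)-\alpha .
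\]
This completes the proof. \hfill$\square$

\medskip
\noindent\textit{Proof of Theorem \ref{t2}.} Take $q=\lceil8/\eps\rceil$,
$\eps'=\eps/(2q)$, $\alpha=\gamma/10$ and $\lambda=\alpha\eps'/2$. Fix a level
$i$. By C4, $|\Delta_i|\le1$. Let $m$ be the mass of the measure \eqref{Q},
and let $A=\{H>0\}$. Points misclassified by $A$ have weight one, so
\begin{equation}\label{cost}
c_i(A)=Q(\chi_A\ne D)\le m .
\end{equation}
We stop for negligible mass only if $m\le\eps'$, and continue only if
$m\ge\eps'/2$. In the latter case the $X$-marginal of $Q/m$ is at most
$(2K/\eps')\mu$, and Theorem \ref{t1} applies with accuracy $\alpha$. Estimate
$E_{Q/m}(Dh')$ for $h'=h$ and $h'=-\chi_A$. We add $\lambda h'$ to $H$ only if
this quantity is at least $\alpha$, and stop only if both values are at most
$2\alpha$.

Let $\Omega(s)=\int_s^\infty\omega$. The potential $\int\Omega(DH)\,dP_i$ is
nonnegative and starts at a value of at most $1/2$. Since $\omega$ is
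$1$-Lipschitz, each update decreases it by at least
$\lambda\alpha m-\lambda^2/2\ge\lambda^2/2$. There are thus at most
$\lambda^{-2}$ updates. If we stop because both correlations are small, then
$c_i(A)\le m(1+2\alpha)/2$ by \eqref{cost}. By Theorem \ref{t1}, every
$G\in\G_k$ satisfies $c_i(G)\ge Q(\chi_G\ne D)\ge m(1-3\alpha)/2$. Under either
stopping rule,
\begin{equation}\label{level}
c_i(A_i)\le(1+\gamma)\inf_{G\in\G_k}c_i(G)+\eps' .
\end{equation}

By convexity, $\Delta_i(y)$ is nondecreasing in $i$. Therefore
\[
\ell(y,\hat f(x))=\ell(y,0)+\sum_{i\le q\hat f(x)}\Delta_i(y)
\le\ell(y,0)+\sum_i\Delta_i(y)1_{A_i}(x),
\]
with equality if $A_1\supseteq\cdots\supseteq A_q$. Put
$\ell_0(y)=\ell(y,0)+\sum_i\min\{\Delta_i(y),0\}$. This equals
$\min_{0\le i\le q}\ell(y,i/q)$ and is nonnegative. Taking expectations gives
$\mathcal R(\hat f)\le E\ell_0+\sum_ic_i(A_i)$. For $f\in\F_k$, the sets
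$G_i=\{f>(i-1)/q\}$ are nested members of $\G_k$, so
\[
E\ell_0+\sum_ic_i(G_i)=\mathcal R(\lceil qf\rceil/q)\le\mathcal R(f)+2/q.
\]
Combining these relations with \eqref{level}, we obtain
\[
\mathcal R(\hat f)\le(1+\gamma)\{\mathcal R(f)+2/q\}+q\eps'
\le(1+\gamma)\mathcal R(f)+\eps .
\]
Theorem \ref{t1} is called $O(q\lambda^{-2})$ times, and each function it
returns is evaluated without reference to the earlier ones. A union bound over
these calls and the estimates gives the stated probability and cost.
\hfill$\square$

\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

\textit{A proper SQ PTAS for agnostic learning of arbitrarily biased ReLUs.}
Preprint, arXiv:2612.46328.

Austin, T., 2020. Multi-variate correlation and mixtures of product measures.
Kybernetika 56.

Awerbuch, B., Kleinberg, R., 2008. Online linear optimization and adaptive
routing. J. Comput. System Sci. 74.

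Chen, S., Klivans, A., Meka, R., 2021. Learning deep ReLU networks is
fixed-parameter tractable. FOCS.

Daniely, A., 2015. A PTAS for agnostically learning halfspaces. COLT.

Diakonikolas, I., Iakovidis, G., Kane, D., Ma, M., 2026. Gaussian partitioning
for reliable learning of multi-index models. arXiv:2611.05264.

Diakonikolas, I., Iakovidis, G., Kane, D., Zarifis, N., 2025. Robust learning
of multi-index models via iterative subspace approximation. FOCS.

Diakonikolas, I., Iakovidis, G., Ma, M., 2026. Near-optimal robust learning of
halfspaces over the hypercube. arXiv:2612.31815.

Diakonikolas, I., Kane, D., Kontonis, V., Tzamos, C., Zarifis, N., 2021.
Agnostic proper learning of halfspaces under Gaussian marginals. COLT.

Diakonikolas, I., Kane, D., Ma, M., 2026. Robust learning of multi-index
models under logconcave distributions via weak partial learners.
arXiv:2610.41961.

Diakonikolas, I., Kane, D., Ren, L., 2023. Near-optimal cryptographic hardness
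of agnostically learning halfspaces and ReLU regression under Gaussian
marginals. ICML.

Eldan, R., 2020. Taming correlations through entropy-efficient measure
decompositions with applications to mean-field approximation. Probab. Theory
Related Fields 176.

Feldman, V., 2010. Distribution-specific agnostic boosting. Innovations in
Computer Science.

Gollakota, A., Gopalan, P., Klivans, A., Stavropoulos, K., 2023. Agnostically
learning single-index models using omnipredictors. NeurIPS.

H\"ardle, W., Hall, P., Ichimura, H., 1993. Optimal smoothing in single-index
models. Ann. Statist. 21.

Haussler, D., 1995. Sphere packing numbers for subsets of the Boolean $n$-cube
with bounded Vapnik--Chervonenkis dimension. J. Combin. Theory Ser. A 69.

Ichimura, H., 1993. Semiparametric least squares (SLS) and weighted SLS
estimation of single-index models. J. Econometrics 58.

Kalai, A., Kanade, V., 2009. Potential-based agnostic boosting. NeurIPS.

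Kalai, A., Sastry, R., 2009. The Isotron algorithm: high-dimensional isotonic
regression. COLT.

Langford, J., Oliveira, R., Zadrozny, B., 2006. Predicting conditional
quantiles via reduction to classification. UAI.

Lasserre, J.B., 2001. Global optimization with polynomials and the problem of
moments. SIAM J. Optim. 11.

Mula, O., Nouy, A., 2024. Moment-SoS methods for optimal transport problems.
Numer. Math. 156.

Otto, F., Villani, C., 2000. Generalization of an inequality by Talagrand and
links with the logarithmic Sobolev inequality. J. Funct. Anal. 173.

Servedio, R., 2007. Every linear threshold function has a low-weight
approximator. Comput. Complexity 16.

Talagrand, M., 1995. Concentration of measure and isoperimetric inequalities
in product spaces. Publ. Math. IH\'ES 81.

Talagrand, M., 1996. Transportation cost for Gaussian and other product
measures. Geom. Funct. Anal. 6.

Wang, P., Zarifis, N., Diakonikolas, I., Diakonikolas, J., 2025. Robustly
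learning monotone single-index models. arXiv:2508.04670.

Zahm, O., Cui, T., Law, K., Spantini, A., Marzouk, Y., 2022. Certified
dimension reduction in nonlinear Bayesian inverse problems. Math. Comp. 91.

Zarifis, N., Wang, P., Diakonikolas, I., Diakonikolas, J., 2024. Robustly
learning single-index models via alignment sharpness. arXiv:2402.17756.
\endgroup

\end{document}
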